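\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}
\title[Effective base point freeness for threefolds]{An effective base point free theorem for threefolds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a nef and big Cartier divisor on a projective klt threefold pair $(X,\Delta)$ over an algebraically closed field of characteristic $p>5$, and suppose that $D-K_X-\Delta$ is nef and big. We prove that $|mD|$ is base point free for every $m\ge 10^6$. The bound is independent of $X$, $\Delta$, $D$ and $p$. We also treat the relative case and divisors of numerical dimension two.
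\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We work over an algebraically closed field $k$ of characteristic $p>0$. Our aim is to bound the multiple in the base point free theorem for threefolds by a universal constant.

\begin{thm}\label{t-main}
Assume $p>5$. Let $(X,\Delta)$ be a three dimensional klt pair, and $\pi:X\to U$ a projective morphism to a quasi-projective variety. Let $D$ be a Cartier divisor which is nef over $U$, and $a$ a positive integer such that $aD-K_X-\Delta$ is nef and big over $U$. Suppose that $D$ is big over $U$ or, more generally, that $\dim\pi(X)\ge1$ or $\nu(D)\ge2$. Then $mD$ is free over $U$ for every integer
$$m\ge 10^6\,a.$$
If $D$ is big over $U$, then also $R^i\pi_*\OO_X(mD)=0$ for these $m$ and all $i>0$.
\end{thm}

Building on \cite{Keel99} and \cite{HX15}, Xu \cite{Xu15} and Birkar \cite{Bir16} proved that $D$ is semi-ample when it is big. Birkar and Waldron \cite{BW17} removed the bigness. Bernasconi \cite{Ber21} showed in large characteristic that $mD$ is free for all sufficiently large $m$, provided $\dim\pi(X)\ge1$ or $\nu(D)\ge1$, and Arvidsson, Bernasconi and Lacini \cite{ABL22} extended this to $p>5$. These theorems give no bound on $m$, and we use them in our proof. In the setting of \cite[Theorem 1.1]{Xu15} we obtain the following statement, which includes the pluricanonical systems of minimal models of log general type.

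\begin{cor}\label{c-main}
Let $p$ and $(X,\Delta)\to U$ be as above. Let $A$ be a $\QQ$-Cartier $\QQ$-divisor, nef over $U$, such that $K_X+\Delta+A$ is nef and big over $U$. If $r$ is a positive integer and $r(K_X+\Delta+A)$ is Cartier, then $mr(K_X+\Delta+A)$ is free over $U$ for all $m\ge10^6$.
\end{cor}

In characteristic $0$, effective base point freeness is a theorem of Koll\'ar \cite{Kol93}, and it rests on Kawamata--Viehweg vanishing. In characteristic $p$ there are effective results for surfaces \cite{Eke88,DF15,Wit17}, although Fujita's conjecture already fails for them \cite{GZZ22}. For Seshadri constants on surfaces and threefolds see \cite{Mur24,Sat24,Ros26}. For threefolds of Fano type in large characteristic, complements are bounded; see \cite{Jia26} and the work of J.~Liu credited there.

The proof of Theorem \ref{t-main} has two parts. The first works in every dimension and for every $p$. Put
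$$N(n,a)=(n+2)^n\max\{a+1,\ (2n+2)^n+2\},\qquad M(n,a)=a+nN(n,a)+1.$$

\begin{thm}\label{t-fpure}
Let $(X,\Delta)$ be a pair of dimension $n\ge1$ with a projective morphism $\pi:X\to U$ to a quasi-projective variety. Let $L$ be a Cartier divisor and $a$ a positive integer such that $L$ and $aL-K_X-\Delta$ are ample over $U$.
\begin{enumerate}
\item If $(X,\Delta)$ is sharply $F$-pure at a closed point $x$, then $mL$ is generated over $U$ at $x$ for all $m\ge M(n,a)$.
\item If $(X,\Delta)$ is sharply $F$-pure outside a finite set, then $mL$ is free over $U$ and $R^i\pi_*\OO_X(mL)=0$ for all $m\ge(2n-1)M(n,a)$ and $i>0$.
\end{enumerate}
\end{thm}

As in \cite{Kol93}, we cut down the base locus one dimension at a time. In place of vanishing theorems we use a lower bound for Seshadri constants at very general points of a component of the base locus. It comes from the gap argument of Ein, K\"uchle and Lazarsfeld \cite{EKL95}, with differentiation replaced by the trace of Frobenius.

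The pairs in Theorem \ref{t-main} need not satisfy the hypothesis of Theorem \ref{t-fpure}(2): for every $p$, a klt pair with arbitrary coefficients can fail to be $F$-pure along a curve. The second part of the proof overcomes this. Over the generic point of each curve in the ample model of $D$, we find a Frobenius splitting whose log discrepancies are at most $14$ times those of $(X,\Delta)$. The minimal model program (MMP) and the bound on the length of extremal rays then let us spread it out at a bounded cost.

Section \ref{s-pre} contains the preliminaries. In Section \ref{s-sesh} we bound Seshadri constants and base loci, and in Section \ref{s-mmp} we carry out the construction on threefolds. The results above are deduced in Section \ref{s-proof}, where we also list the cases which we do not reach.

\bigskip
\noindent{\bf Notation and Conventions}: Our terminology is that of \cite{Kol13}, and of \cite{SS10} for $F$-singularities. Varieties are integral but not necessarily normal. In a pair $(X,\Delta)$, $X$ is normal, $\Delta$ is an effective $\QQ$-divisor and $K_X+\Delta$ is $\QQ$-Cartier. We write $A(E;X,\Delta)$ for log discrepancies, $\nu$ for the numerical dimension, $F$ for the absolute Frobenius, and $L^m$ for the powers of a line bundle. Log resolutions exist in dimension three by \cite{CP}. The statements above are insensitive to enlarging $k$, so we assume that $k$ is uncountable.

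\section{Preliminary}\label{s-pre}
In Sections \ref{ss-basic} and \ref{ss-cartier}, $X$ is a variety of dimension $n\ge1$, projective over an affine variety $U$ (possibly a point), and $L$ is an ample line bundle on $X$.

\subsection{Basic facts}\label{ss-basic}

\begin{lem}\label{l-powers}
Let $(R,\fm)$ be a Noetherian local $k$-algebra of dimension $r$, and $\fb$ an $\fm$-primary ideal. There is an integer $c$ such that
$$\fb^{(r+s)Q+c}\subset(\fb^{s+1})^{[Q]}$$
for all integers $s\ge0$ and all powers $Q$ of $p$. If $R$ is regular, $r\ge1$ and $\fb=\fm$, we can take $c=0$.
\end{lem}
\begin{proof}
The residue field is infinite, so there are $c$ and an ideal $J\subset\fb$ with $r$ generators such that $\fb^{t+c}\subset J^t$ for all $t$ (see \cite[8.3.7]{HS06}). If $r\ge 1$ and $e_1+\dots+e_r\ge(r+s)Q$, then $\sum\lfloor e_i/Q\rfloor>s$. If $r=0$, then $\fb$ is nilpotent.
\end{proof}

For a closed point $x\in X$, the \emph{Seshadri constant} $\ve(L;x)\in(0,\infty]$ is the infimum of $L\cdot C/\mult_xC$ over the complete irreducible curves $C$ through $x$. We will often use that if a section of $L^m$ lies in $\fm_x^sL^m$ and does not vanish identically on $C$, then $mL\cdot C\ge s\mult_xC$.

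\begin{lem}\label{l-jets}
\begin{enumerate}
\item If $0<\theta<\ve(L;x)$, then $H^0(X,L^t)$ surjects onto $L^t\otimes\OO_X/\fm_x^{\lceil\theta t\rceil}$ for all $t\gg0$.
\item Suppose that $X$ is projective, and let $\ve(L)$ be the supremum of $\ve(L;x)$ over the smooth closed points. Then the smooth points with $\ve(L;x)=\ve(L)$ form a countable intersection of dense open sets.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mu$ be the blow up of $\fm_x$, with exceptional Cartier divisor $E$. For $\theta>0$, the class $\mu^*L-\theta E$ is ample if and only if $\theta<\ve(L;x)$. In (1) we may increase $\theta$ to a rational number. Since $R\mu_*\OO(-sE)=\fm_x^s$ for $s\gg0$, Serre vanishing gives $H^1(X,\fm_x^{\lceil\theta t\rceil}L^t)=0$ for $t\gg0$. The blow ups of the smooth points form a family, so (2) follows from the openness of ampleness.
\end{proof}

\subsection{Cartier operators}\label{ss-cartier}

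\begin{defn}
Let $a$ be a positive integer. A \emph{Cartier operator of weight $a$} on $(X,L)$ is an $\OO_X$-linear map $\phi:F^e_*L^a\to L^a$ with $e\ge1$. We denote by $X_\phi$ the open set where it is surjective.
\end{defn}

Put $q=p^e$. The iterate $\phi^j$ is again a Cartier operator of weight $a$, and $X_{\phi^j}=X_\phi$. Whenever we use $\phi^j$ we write $Q=q^j$. After twisting, $\phi^j$ gives maps
$$\phi^j:H^0(X,L^{a+Q(m-a)})\to H^0(X,L^m).$$
In a local trivialization we have $\phi^j(g^Qf)=g\phi^j(f)$, so $\phi^j(I^{[Q]})\subset I$ for every ideal $I$.

If $X$ is normal, duality identifies the maps $F^e_*L^a\to L^a$ with the sections of $\OO_X((q-1)(aL-K_X))$. Multiplying a section by a function $g$ corresponds to replacing $\phi$ by $\phi(g\,\cdot)$, and the section of $\phi^j$ is the $\frac{Q-1}{q-1}$-th power of the section of $\phi$ (see \cite{Sch09}).

\begin{lem}\label{l-pair}
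Let $(X,\Delta)$ be a pair which is sharply $F$-pure at $x$, with $aL-K_X-\Delta$ ample. Then $x\in X_\phi$ for some Cartier operator $\phi$ of weight $a$.
\end{lem}
\begin{proof}
For infinitely many $q$, the sheaf $\OO_X(\lfloor(q-1)(aL-K_X-\Delta)\rfloor)$ has a germ at $x$ which gives a surjective map. For $q\gg0$ this sheaf is globally generated. So the map can be written as $\sum\phi_i(g_i\,\cdot)$ with $\phi_i$ global, and one of the $\phi_i$ is surjective at $x$.
\end{proof}

The next lemma is the argument of Musta\c{t}\u{a} and Schwede \cite{MS14}.

\begin{lem}\label{l-gen}
Let $\phi$ have weight $a$, let $x\in X_\phi$ be a closed point, and let $s\ge0$ be an integer. If $m>a$ and $(m-a)\ve(L;x)>n+s$, then the image of $\phi$ in $H^0(X,L^m)$ surjects onto $L^m\otimes\OO_X/\fm_x^{s+1}$.
\end{lem}
\begin{proof}
By Lemmas \ref{l-powers} and \ref{l-jets}, for $j\gg0$ every germ of $L^{a+Q(m-a)}$ at $x$ agrees with a global section modulo $(\fm_x^{s+1})^{[Q]}$. Now apply $\phi^j$, which is surjective on stalks at $x$.
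\end{proof}

We need to restrict Cartier operators to components of base loci. The following is a form of Schwede's $F$-adjunction \cite{Sch09}. As in \cite{CTX15}, the centre is cut out by a section which depends on $Q$.

\begin{prop}\label{p-adj}
Let $\phi$ have weight $a$, and let $Z\subset X$ be a closed subvariety whose generic point $\eta$ lies in $X_\phi$. Let $s_i\in H^0(X,L^{m_i})$, with $0\le m_i\le m$, be finitely many sections which generate an $\fm_\eta$-primary ideal $\fb\subset\OO_{X,\eta}$. Suppose that $\gamma\ge0$ and $c$ satisfy
$$\fb^{t}\subset\fm_\eta^{[Q]}\qquad\text{for all powers $Q$ of $p$ and all }t\ge\gamma Q+c.$$
Then $(Z,L|_Z)$ has a nonzero Cartier operator of weight $b$ for every integer $b>a+\gamma m$.
\end{prop}

By Lemma \ref{l-powers}, we can always take $\gamma=n-\dim Z$.

\begin{proof}
Choose finitely many sections $t_i$ of some $L^h$ which generate the ideal of $Z$, and $l$ with $\fm_\eta^l\subset\fb$. Trivialize $L$ at $\eta$ and put
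$$J=\{f\in\OO_{X,\eta}\mid\phi^j(f\OO_{X,\eta})\subset\fm_\eta\}.$$
This is a proper ideal containing $\fm_\eta^{[Q]}$. Let $u_1$ be a monomial in the $s_i$, possibly empty, of maximal length among those not in $J$. It has fewer than $\gamma Q+c$ factors, and $\fb u_1\subset J$. Let $u_2$ be a monomial in the $t_i$ of maximal length such that $u_1u_2\notin J$. It has fewer than $l$ factors, and $\fm_\eta u_1u_2\subset J$.

The degree of $u_1u_2$ is at most $m(\gamma Q+c)+hl$. Since $b-a>\gamma m$, for $j\gg0$ we can multiply it by a section not vanishing at $\eta$ to obtain $u\in H^0(X,L^{(Q-1)(b-a)})$. Then $\psi=\phi^j(u\,\cdot)$ is a Cartier operator of weight $b$ on $X$. It preserves the ideal of $Z$ at $\eta$, hence everywhere, because $Z$ is integral. The induced operator on $Z$ is nonzero since $u\notin J$.
\end{proof}

\subsection{Results on threefolds}
We will use the following known results.

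\begin{thm}\label{t-known}
Assume $p>5$. Let $(X,\Delta)$ be a three dimensional klt pair, and $X\to U$ a projective contraction onto a normal quasi-projective variety.
\begin{enumerate}
\item Let $D$ be a Cartier divisor, nef over $U$, such that $aD-K_X-\Delta$ is nef and big over $U$ for some $a>0$. If $\dim U\ge1$ or $\nu(D)\ge1$, then $mD$ is free over $U$ for all $m\gg0$ \textup{(\cite{Ber21}, \cite[Corollary 1.5]{ABL22})}.
\item $X$ has rational singularities \textup{(\cite[Corollary 1.3]{ABL22})}.
\item If $K_X+\Delta$ is big over $U$, then $(X,\Delta)$ has a $\QQ$-factorial log minimal model over $U$, whose log canonical divisor is semi-ample over $U$ \textup{(\cite{Bir16,Xu15})}.
\item If $X$ is $\QQ$-factorial, then $\overline{NE}(X/U)$ is generated by its $(K_X+\Delta)$-nonnegative part and by curves $C$ with $0<-(K_X+\Delta)\cdot C\le6$ \textup{(\cite[Theorem 1.1]{BW17} if $\dim U=0$, and \cite[Section 9]{BMP23} if $\dim U>0$)}.
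\item If $U$ is affine and $A$ is a $\QQ$-divisor which is nef and big over $U$, then there is a klt pair $(X,\Delta')$ with $\Delta'\sim_\QQ\Delta+A$ \textup{(\cite[Proposition 2.3]{Xu15})}.
\end{enumerate}
\end{thm}

\section{Bounding Seshadri constants and base loci}\label{s-sesh}

\subsection{Very general points}

\begin{thm}\label{t-generic}
Let $L$ be an ample line bundle on a projective variety $Z$ of dimension $d\ge1$. Suppose that $(Z,L)$ has a nonzero Cartier operator $\phi$ of weight $a$. Put $\ve=\ve(L)$, and let $\kappa\ge a\ve+2d+1$ be a real number. Then $\ve>1/(\kappa^d+2)$.
\end{thm}

\begin{proof}
Suppose that $(\kappa^d+2)\ve\le1$, and that $d$ is minimal among all counterexamples. Let $Z^0$ be the dense open subset of the smooth locus on which $\phi$ generates $\mathcal{H}om(F^e_*L^a,L^a)$ as an $F^e_*\OO_Z$-module. The iterates $\phi^j$ are generators there as well. Thus for a closed point $y\in Z^0$ and a germ $f$ at $y$:
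\begin{enumerate}
\item[(i)] $\ord_y\phi^j(f)\ge\ord_y(f)/Q-d$, by Lemma \ref{l-powers};
\item[(ii)] if $\ord_yf<Q$, then $\phi^j(gf)$ is a unit for some germ $g$, because $f$ is part of a basis of the free module $F^{ej}_*\OO_{Z,y}$.
\end{enumerate}
Let $G$ be the set of closed points $y\in Z^0$ with $\ve(L;y)=\ve$. By Lemma \ref{l-jets}(2), if a subvariety meets $G$, then its very general points lie in $G$. Fix $z\in G$.

\medskip\noindent\emph{Step 1: a multiplicity locus.}
Since $L^d\ge1$, counting conditions gives a nonzero section $s\in H^0(Z,L^l)$, for some $l>0$, whose order $w=\ord_zs$ satisfies $l<(1+\kappa^{-d})w$. The sets
$$Z_i=\{y\in Z^0\mid\ord_ys\ge\kappa^{-i}w\},\qquad0\le i\le d,$$
form an increasing chain of proper closed subsets of $Z^0$ through $z$. Hence $\dim_zZ_i=\dim_zZ_{i+1}$ for some $i<d$, and $Z_i$ and $Z_{i+1}$ have a common irreducible component through $z$. Let $W$ be its closure in $Z$. Put $t=\kappa^{i+1}/w$ and $\delta=tl$. Then $\delta<\kappa^d+1$, and
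$$t\ord_ys\ge\kappa\ \text{ on }W\cap Z^0,\qquad t\ord_ys<1\ \text{ on }Z^0\setminus Z_{i+1}.$$

\medskip\noindent\emph{Step 2: $W$ is a component of a base locus.}
Let $m$ be the least integer greater than $a+\delta+d/\ve$. Then
\begin{equation}\label{e-m}
m\ve<a\ve+(\kappa^d+2)\ve+d\le\kappa-d.
\end{equation}
Let $\Lambda\subset H^0(Z,L^m)$ be the space of sections of order at least $\kappa-d$ at every point of $W\cap Z^0$. We claim that a point $y\in G\setminus Z_{i+1}$ is not a base point of $\Lambda$.

For $j\gg0$ the section $f=s^{\lceil tQ\rceil}$ has $\ord_yf<Q$. Choose $g$ as in (ii). Since $(m-a-\delta)\ve>d$, for $j\gg 0$ Lemma \ref{l-jets}(1) gives
$$u\in H^0(Z,L^{a+Q(m-a)-l\lceil tQ\rceil})$$
which agrees with $g$ modulo $\fm_y^{dQ}\subset\fm_y^{[Q]}$. Then $\phi^j(uf)$ does not vanish at $y$, and it lies in $\Lambda$ by (i). This proves the claim.

Let $W'$ be an irreducible component of $\Bs\Lambda$ containing $W$. It contains $z$, so $G\cap W'$ is dense in $W'$. By the claim $W'\cap Z^0\subset Z_{i+1}$, and therefore $W'=W$.

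\medskip\noindent\emph{Step 3: $W$ is a smaller counterexample.}
Let $y\in W$ be very general. Then $y\in G$, and $y$ lies on no other component of $\Bs\Lambda$. By \eqref{e-m}, every curve $C\not\subset W$ through $y$ satisfies
$$\frac{L\cdot C}{\mult_yC}\ge\frac{\kappa-d}{m}>\ve=\ve(L;y).$$
It follows that $d'=\dim W$ is positive and that $\ve(L|_W)=\ve(L|_W;y)=\ve$.

Put $r=d-d'\ge1$. The sections in $\Lambda$ have order at least $\kappa-d$ in the regular local ring of $Z$ at the generic point of $W$. So Proposition \ref{p-adj} applies with $\gamma=r/(\kappa-d)$, and gives a nonzero Cartier operator on $(W,L|_W)$ of weight $a'\le a+rm/(\kappa-d)+1$. By \eqref{e-m},
$$a'\ve+2d'+1\le a\ve+r+\ve+2d'+1\le a\ve+2d+1\le\kappa.$$
As $(\kappa^{d'}+2)\ve\le1$, this contradicts the minimality of $d$.
\end{proof}

\subsection{Arbitrary points}
We return to the setting of Section \ref{ss-cartier}.

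\begin{thm}\label{t-point}
Let $\phi$ be a Cartier operator of weight $a$ on $(X,L)$, and $x\in X_\phi$ a closed point. Then $\ve(L;x)\ge1/N(n,a)$. For $m\ge M(n,a)$, the image of $\phi$ in $H^0(X,L^m)$ contains a section which does not vanish at $x$.
\end{thm}
\begin{proof}
Put $m_i=(n+2)^i\max\{a+1,(2n+2)^n+2\}$, so that $m_n=N(n,a)$. Let $X_u$ be the fibre of $X\to U$ through $x$, and set
$$\Lambda_i=H^0(X,\fm_xL^{m_i}),\qquad B_i=\Bs\Lambda_i\cap X_u\cap X_\phi.$$
Then $B_{i+1}\subset B_i$. Let $Z$ be the closure of an irreducible component of $B_i$ of dimension $d\ge1$. It is projective. We claim that $Z\not\subset\Bs\Lambda_{i+1}$.

Apply Proposition \ref{p-adj} to finitely many sections in $\Lambda_i$ which generate its base ideal, together with functions on $U$ which generate $\fm_u$. We get a nonzero Cartier operator on $(Z,L|_Z)$ of weight
$$a'=a+(n-d)m_i+1\le(n-d+1)m_i.$$
If $\ve(L|_Z)<1/m_i$, then $a'\ve(L|_Z)+2d+1\le2n+2$, and Theorem \ref{t-generic} with $\kappa=2n+2$ gives $\ve(L|_Z)>1/m_i$, which is absurd. Thus $\ve(L|_Z)\ge1/m_i$.

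Let $z\in Z$ be very general. The sections in $\Lambda_i$ vanish at $z$, and a complete curve through $z$ which is not contained in $Z$ is not contained in $\Bs\Lambda_i$. Hence $\ve(L;z)\ge1/m_i$. Since $m_{i+1}-a>(n+1)m_i$, Lemma \ref{l-gen} shows that $H^0(X,L^{m_{i+1}})$ surjects onto $\OO_X/\fm_z^2$. The image of $\Lambda_{i+1}$ has codimension at most one, so it either contains a unit or equals $\fm_z/\fm_z^2$. Thus $z$ is not a base point of $\Lambda_{i+1}$, or it is an isolated one. This proves the claim.

By the claim, $B_n$ is finite. So no complete curve through $x$ lies in $\Bs\Lambda_n$, and $\ve(L;x)\ge1/m_n$. The last assertion follows from Lemma \ref{l-gen}.
\end{proof}

\begin{thm}\label{t-finite}
Suppose that all but finitely many closed points of $X$ lie in $X_\phi$ for some Cartier operator $\phi$ of weight $a$. Then $L^m$ is globally generated and $H^i(X,L^m)=0$ for all $m\ge(2n-1)M(n,a)$ and $i>0$.
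\end{thm}
\begin{proof}
Write $M=M(n,a)$. Choose $\phi_1,\dots,\phi_r$ of weight $a$ such that $\Sigma=X\setminus\bigcup X_{\phi_i}$ is finite. Passing to iterates, we may assume that they have the same $q=p^e$, and that $L^t$ has no higher cohomology for $t\ge q$. The image of their sum
$$\Phi:(F^e_*L^a)^{\oplus r}\to L^a$$
is $IL^a$ for an ideal $I$ with zero set $\Sigma$. By Theorem \ref{t-point}, there are sections $s_1,\dots,s_l\in H^0(X,IL^M)$ without common zeros outside $\Sigma$, each of which is the image of a global section under the twist of $\Phi$. For $t\ge0$, multiplication by any of them factors as
$$IL^t\subset L^t\longrightarrow(F^e_*L^{a+q(t+M-a)})^{\oplus r}\stackrel{\Phi}{\longrightarrow}IL^{t+M}.$$
Hence it induces zero on $H^i$ for all $i>0$.

Consider the Koszul complex of $s_1,\dots,s_l$ tensored with $IL^m$. Its term $\mathcal K_j$ in degree $-j$ is a direct sum of copies of $IL^{m-jM}$. The complex is exact outside $\Sigma$, so its hypercohomology vanishes in positive degrees. We show by descending induction on $i$, for $1\le i\le n$, that
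$$H^i(X,IL^m)=0\qquad\text{if }m\ge(2(n-i)+1)M.$$
In the hypercohomology spectral sequence, the differentials leaving $H^i(X,\mathcal K_0)$ are zero, and those arriving come from $H^{i+j-1}(X,\mathcal K_j)$ with $j\ge1$. The one with $j=1$ is zero by the previous paragraph. For $j\ge2$ the source vanishes, by induction or because $i+j-1>n$. So $H^i(X,\mathcal K_0)$ survives, and must be zero.

Now let $m\ge(2n-1)M$. Since $\OO_X/I$ has finite support, $H^i(X,L^m)=0$ for $i>0$. Moreover $H^0(X,L^m)$ surjects onto $L^m\otimes\OO_X/I$, so $L^m$ is generated along $\Sigma$. It is generated at the other points by Theorem \ref{t-point}.
\end{proof}

\section{Constructing Cartier operators by running MMP}\label{s-mmp}
In this section $p>5$. Let $f:X\to V$ be a contraction of normal varieties which are projective over an affine variety $U$. Let $L$ be an ample line bundle on $V$, and $(X,\Delta)$ a three dimensional klt pair with
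$$K_X+\Delta\sim_\QQ af^*L$$
for a positive integer $a$. We assume that we are in one of the following cases:
\begin{enumerate}
\item[(I)] $f$ is birational;
\item[(II)] $\dim V=2$, and $\Delta$ has positive degree on the generic fibre of $f$.
\end{enumerate}

\begin{thm}\label{t-operator}
Let $\xi$ be the generic point of a curve in $V$. Then $(V,L)$ has a Cartier operator of weight $15a+99$ which is surjective at $\xi$.
\end{thm}

Take a log resolution $Y\to X$, let $g:Y\to V$ be the induced morphism, and write the pull back of $K_X+\Delta$ as
$$K_Y+\Delta_Y,\qquad\Delta_Y=\sum\delta_EE,\qquad\delta_E<1.$$
Put $S=\Spec\OO_{V,\xi}$. Then $Y_S=Y\times_VS$ is a regular surface, projective over $S$. On it and on its models over $S$, we call a prime divisor \emph{vertical} if it lies in the closed fibre. We choose $Y$ so that $\Supp\Delta_Y$ and the closures of the vertical divisors form a simple normal crossing divisor. The non-vertical divisors on $Y_S$ come from $X$, so they have $\delta_E\ge0$.

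\subsection{A splitting with small log discrepancies}

\begin{prop}\label{p-local}
There are a birational morphism $Y_S\to W$ to a normal surface projective over $S$, and a map $\psi:F^e_*\OO_W\to\OO_W$ with $\psi(1)=1$, with the following properties. View $\psi$ as a rational section of $\omega_Y^{1-q}$, where $q=p^e$, and let $(q-1)\sum\tau_EE$ be its divisor on $Y_S$. Then
\begin{enumerate}
\item $1-\tau_E\le14(1-\delta_E)$ for every prime divisor $E$ on $Y_S$;
\item $\tau_E\ge0$ if $E$ is not vertical;
\item in case \textup{(II)}, there is a vertical $E_0$ with $\tau_{E_0}\ge0$ and $\delta_{E_0}\ge0$.
\end{enumerate}
\end{prop}

We recall the local structure of a dlt surface pair $(W,C)$ with $C$ reduced; see \cite[2.31 and 3.35--3.36]{Kol13}. The components of $C$ are regular. At a point where two of them meet, the pair is simple normal crossing and the different has coefficient $1$. At any other point of $C$ the different has coefficient $1-1/l$, where $l$ is a positive integer such that $l$ times any Weil divisor is Cartier there.

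\begin{proof}
Degrees of vertical curves are taken over $k(\xi)$, and nefness is over $S$.

\medskip\noindent\emph{Step 1: increasing the boundary.}
For $1\le t\le14/13$, put
$$B_t=\sum_{E\text{ vertical}}E+\sum_{E\text{ not vertical}}\min\{1,t\delta_E\}E.$$
The divisor $K_{Y_S}+B_t$ is numerically equivalent to $B_t-\Delta_Y\ge0$. Running the MMP for surfaces \cite[Theorem 1.1]{Tan18}, we obtain a $\QQ$-factorial dlt minimal model $\mu_t:Y_S\to W_t$ over $S$. Write $\mu_{t*}B_t=C_t+t\Delta_t$, where $C_t$ is the part with coefficient one. Then
$$K_{Y_S}+B_t=P_t+N_t,\qquad P_t=\mu_t^*(K_{W_t}+C_t+t\Delta_t),$$
where $N_t\ge0$ and $\Supp N_t$ is the exceptional locus of $\mu_t$.

By the negativity lemma, $N_t$ is the smallest effective vertical divisor $N$ such that $K_{Y_S}+B_t-N$ is nef. This condition consists of finitely many linear inequalities, so $N_t$ is continuous and piecewise linear in $t$. Thus we can cut $[1,14/13]$ into finitely many intervals, in whose interiors $W_t$, $C_t$ and $\Delta_t$ are constant. There the derivative of $N_t$ is $(\mu_t^{-1})_*\Delta_t-\mu_t^*\Delta_t\le0$. Hence $N_t$ is nonincreasing. Let $W$, $C$ and $\Delta'$ denote $W_t$, $C_t$ and $\Delta_t$ for $t=14/13$. We have shown that $W$ dominates every $W_t$.

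The divisor $K_{Y_S}+\Delta_Y\sim_\QQ0$ is the pull back of
\begin{equation}\label{e-crep}
K_W+C+\Delta'-H,\qquad\text{where }H=\sum_{E\subset C}(1-\delta_E)E.
\end{equation}
Note that $H$ is effective and has the same support as $C$.

\medskip\noindent\emph{Step 2: $-(K_W+C)$ is nef.}
We may assume $W\ne S$. Let $\Gamma_t$ be the sum of the vertical curves on $W_t$, and $\Gamma$ the same sum on $W$. As $\Gamma$ is connected and reduced, $H^0(\Gamma,\OO_\Gamma)$ is a field. Let $h$ be its degree over $k(\xi)$. If $\Gamma_t\ne0$, then $\Gamma$ surjects onto the nodal curve $\Gamma_t$, and adjunction gives
$$(K_{W_t}+C_t)\cdot\Gamma_t\ge\deg\omega_{\Gamma_t}=-2\chi(\OO_{\Gamma_t})\ge-2h.$$
The outer inequality also holds if $\Gamma_t=0$.

Consider $\rho(t)=(K_{W_t}+C_t+t\Delta_t)\cdot\Gamma_t$. This is the sum of the degrees of $P_t$ on the vertical curves of $Y_S$, so it is continuous. On each of our intervals $\rho(t)=\alpha+\beta t$ with $\alpha\ge-2h$. Therefore $(\rho(t)+2h)/t$ is nonincreasing. Since $N_1\le B_1-\Delta_Y$, the nef divisor $P_1$ is numerically equivalent to an effective vertical divisor. The intersection form on vertical divisors is negative semi-definite, so $P_1\equiv0$ and $\rho(1)=0$. We conclude that $\rho(14/13)\le2h/13$. As $P_{14/13}$ is nef and $\Delta'$ has no vertical component, every vertical curve $C_1\subset W$ satisfies
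\begin{equation}\label{e-small}
(K_W+C)\cdot C_1\le 2h/13<h/6.
\end{equation}

If $C\ne C_1$, then $C_1$ meets another component of $C$. Computed over the field $H^0(C_1,\OO_{C_1})$, the degree of $(K_W+C)|_{C_1}$ is then an integer $\ge-1$ plus a sum of numbers of the form $1-1/l$. If such a number is positive, it is at least $1/6$. Since $H^0(C_1,\OO_{C_1})$ contains $H^0(\Gamma,\OO_\Gamma)$, this would contradict \eqref{e-small}. So $(K_W+C)\cdot C_1\le0$.

If all components of $C$ are vertical, then \eqref{e-crep} gives
\begin{equation}\label{e-neg}
(K_W+C)\cdot H=H^2-\Delta'\cdot H<0.
\end{equation}
Indeed, $H^2<0$ in case (I), while $H^2\le0$ and $\Delta'\cdot H>0$ in case (II). In particular this settles the remaining case $C=C_1$.

\medskip\noindent\emph{Step 3: the splitting.}
We find a boundary $B$ on $W$ with $C-H\le B\le C$, and a splitting $\psi$ of $W$ whose divisor is at least $(q-1)B$. The argument follows those of \cite[Section 3]{HX15} and \cite{Das15}.

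If $W=S$, take $B=(1-1/l)C$ with $l\gg0$. The pair $(S,B)$ is klt with standard coefficients. Since $p>5$, it is strongly $F$-regular \cite[Theorem 5.1]{DW22}, which gives $\psi$.

Assume $W\ne S$. Call a component of $C$ a \emph{root} if it is not vertical, or if $K_W+C$ has negative degree on it. By \eqref{e-neg} there is a root. Let $d_i$ be the distance from a component $C_i$ to the set of roots in the dual graph of $C$, which is connected. For a small rational $\eta>0$, the divisor $\sum\eta^{d_i}C_i$ has positive degree on every component which is not a root. There is a nonzero effective vertical divisor whose negative is nef. Subtract the largest multiple of it which keeps $\sum\eta^{d_i}C_i$ effective, and then slightly increase all but one of the zero coefficients. We obtain a vertical curve $C_0$ and a $\QQ$-divisor $G\ge0$ with support $C-C_0$, which has positive degree on every component that is not a root. For a small rational $\epsilon>0$, put $B=C-\epsilon G$. Then $B\ge C-H$, $\lfloor B\rfloor=C_0$, and $-(K_W+B)$ is ample by Step 2.

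Write $(K_W+B)|_{C_0}=K_{C_0}+B_0$. Let $B_0'$ be obtained from the different of $(W,C)$ on $C_0$ by lowering each coefficient $1$ to $1-1/l$, with $l\gg0$. Then $B_0\le B_0'$. Also $\deg(K_{C_0}+B_0')<0$: this follows from Step 2 if $C\ne C_0$, and from \eqref{e-neg} if $C=C_0$. So $(C_0,B_0')$ is a log Fano curve with standard coefficients. For $p>5$ such a pair is globally $F$-regular (\cite{Wat91}, and \cite[Proposition 5.5]{ST20} over $F$-finite fields). Hence so is $(C_0,B_0)$.

Put $M_q=\lfloor(1-q)(K_W+B)\rfloor$. The sections of $\OO_W(M_q)$ are the maps $F^e_*\OO_W\to\OO_W$ with divisor at least $(q-1)B$. They preserve the ideal of $C_0$, and restriction to $C_0$ gives the residue map
$$\OO_W(M_q)/\OO_W(M_q-C_0)\hookrightarrow\OO_{C_0}((1-q)K_{C_0}).$$
Up to Cartier multiples of $K_W+B$, there are only finitely many divisors $M_q$. This has two consequences. First, by the definition of the different, the image contains $\OO_{C_0}(\lfloor(1-q)(K_{C_0}+B_0)\rfloor-Z)$ for an effective divisor $Z$ independent of $q$. Second, $H^1(W,\OO_W(M_q-C_0))=0$ for $q\gg0$, by Serre vanishing. By global $F$-regularity, for arbitrarily large $q$ the image has a global section which splits $C_0$, and this lifts to $\psi\in H^0(W,\OO_W(M_q))$. The function $\psi(1)\in H^0(W,\OO_W)=\OO_{V,\xi}$ restricts to $1$ on $C_0$. So it is a unit, and we can rescale to get $\psi(1)=1$.

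\medskip\noindent\emph{Step 4: the three properties.}
Let $(q-1)T$ be the divisor of $\psi$ on $W$. Then $1-\tau_E=A(E;W,T)$, and (2) holds since $T\ge0$. The pair $(W,C+\frac{14}{13}\Delta')$ is log canonical, which says that $A(E;W,C)\le14A(E;W,C+\Delta')$. Using $T\ge C-H$ and \eqref{e-crep}, we get
$$1-\tau_E\le A(E;W,C)+\ord_EH\le14\big(A(E;W,C+\Delta')+\ord_EH\big)=14(1-\delta_E).$$
This is (1).

For (3), let $\widetilde W\to W$ be the minimal resolution, which is dominated by $Y_S$. Every divisor $E$ on $\widetilde W$ has $\tau_E\ge0$. Suppose that all the vertical ones have $\delta_E<0$. Some vertical divisor $E_1$ on $Y_S$ comes from $X$. It has $\delta_{E_1}\ge0$, so its centre on $\widetilde W$ is a closed point $\widetilde w$. Let $\widetilde\Delta$ be the non-vertical part of the push forward of $\Delta_Y$ to $\widetilde W$. Then $\mult_{\widetilde w}\widetilde\Delta>1$. Otherwise $(\widetilde W,\widetilde\Delta)$ would be canonical at $\widetilde w$, and the negative vertical coefficients would force $\delta_{E_1}<0$.

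Let $w\in W$ be the image of $\widetilde w$. If $w$ is a node of $C$, then $W$ is regular at $w$ and $\Delta'$ avoids $w$, so $\mult_{\widetilde w}\widetilde\Delta<1$. Otherwise $w$ lies on a single component $C_1$ of $C$, which is vertical. The different of $(W,C+\Delta')$ at $w$ has coefficient $1-1/l+(C_1\cdot\Delta')_w\le1$, where $lC_1$ is Cartier at $w$. By the projection formula, $\mult_{\widetilde w}\widetilde\Delta\le(lC_1\cdot\Delta')_w\le1$. In both cases we have a contradiction.
\end{proof}

\subsection{Spreading out the splitting}

\begin{proof}[Proof of Theorem \ref{t-operator}]
Take $\psi$ as in Proposition \ref{p-local}, and put $b=15a+99$.

We first choose a set $\mathcal P$ of prime divisors on $Y$. In case (I), it consists of the divisors which are not $g$-exceptional. In case (II), it consists of $E_0$ and of the birational transforms of those divisors on $X$ which dominate either $V$ or a curve other than $\overline{\{\xi\}}$. In both cases $\delta_E\ge0$ for all $E\in\mathcal P$, and $\tau_E\ge0$ for those $E\in\mathcal P$ which meet $Y_S$.

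Let $V'\subset V$ be a nonempty open set. A rational function on $Y$ which is regular along every $E\in\mathcal P$ meeting $g^{-1}(V')$ belongs to $\OO_V(V')$. Indeed, it lies in $k(V)$, in case (II) because it is regular on the generic fibre, and every prime divisor on the normal variety $V$ is dominated by a member of $\mathcal P$. Let $\mathcal R(l,t)$ be the space of rational sections of $\omega_Y^{-l}\otimes g^*L^t$ with no pole along any member of $\mathcal P$. For $Q$ a power of $p$, an element of $\mathcal R(Q-1,b(Q-1))$ acts on the rational sections of $g^*L^b$ and preserves regularity along each $E\in\mathcal P$. Hence it defines a Cartier operator of weight $b$ on $(V,L)$.

Define a boundary $\Theta=\sum\theta_EE$ on $Y$ by
$$14\,\theta_E=\begin{cases}
\min\{15\delta_E,\ 13+\delta_E\}&\text{if }E\in\mathcal P,\\
\max\{0,\ 13+\delta_E\}&\text{if $E\notin\mathcal P$ and $E$ is vertical},\\
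0&\text{otherwise.}\end{cases}$$
Then $(Y,\Theta)$ is log smooth and klt. Put $R=15\Delta_Y-14\Theta$. Its coefficients along $\mathcal P$ are nonnegative. Every prime divisor on $Y_S$ is vertical or lies in $\mathcal P$, and Proposition \ref{p-local}(1) reads $15\delta_E-\tau_E\le13+\delta_E$. Therefore
\begin{equation}\label{e-R}
\textstyle\sum\tau_EE\ge R\qquad\text{on }Y_S.
\end{equation}
Moreover,
\begin{equation}\label{e-lin}
14(K_Y+\Theta+7g^*L)\sim_\QQ-K_Y-R+(b-1)g^*L.
\end{equation}

The divisor $K_Y+\Theta$ is big over $V$. In case (II) this holds because $\theta_E>\delta_E$ for the components of $\Delta_Y$ which dominate $V$. By Theorem \ref{t-known}(3), $(Y,\Theta)$ has a log minimal model $(Y^{\rm m},\Theta^{\rm m})$ and a canonical model $(Y^{\rm c},\Theta^{\rm c})$ over $V$. We keep writing $L$ for its pull backs. A $(K_{Y^{\rm m}}+\Theta^{\rm m})$-negative curve over $U$ is not contracted to a point of $V$, so $L$ has degree at least $1$ on it. By Theorem \ref{t-known}(4), $K_{Y^{\rm m}}+\Theta^{\rm m}+6L$ is nef over $U$. Thus $K_{Y^{\rm c}}+\Theta^{\rm c}+tL$ is nef for $t=6$ and ample for $t\gg0$, so it is ample for $t=7$. By Serre vanishing and Castelnuovo--Mumford regularity, its sufficiently divisible multiples have globally generated push forwards to $V$. In view of \eqref{e-lin}, we can fix a multiple $l$ of $q-1$ such that $lR$ is integral and
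$$g_*\OO_Y(-l(K_Y+R))\otimes L^{(b-1)l}$$
is globally generated. The global sections of this sheaf lie in $\mathcal R(l,(b-1)l)$.

Trivialize $L$ at $\xi$. For a multiple $i$ of $q-1$, let $\sigma_i$ be the $\frac{i}{q-1}$-th power of the rational section $\psi$. By \eqref{e-R}, $\sigma_l$ lies in the stalk of the above sheaf at $\xi$. So it is an $\OO_{V,\xi}$-linear combination of elements of $\mathcal R(l,(b-1)l)$.

Let $Q=q^j$, and write $Q-1=rl+i$ with $0\le i<l$. There are finitely many possible $\sigma_i$, and if one of them has a pole along $E\in\mathcal P$, then $\xi\notin g(E)$. Hence for all $t\gg0$, each $\sigma_i$ becomes an element of $\mathcal R(i,t)$ after multiplication by a section of $L^t$ which does not vanish at $\xi$. Take $j\gg0$ and $t=b(Q-1)-(b-1)rl\ge Q-1$. Expanding $\sigma_{Q-1}=\sigma_l^r\sigma_i$, we obtain an equality of maps
$$\psi^j=\sum_\alpha\phi_\alpha(c_\alpha\,\cdot),\qquad\phi_\alpha\in\mathcal R(Q-1,b(Q-1)),\quad c_\alpha\in\OO_{V,\xi}.$$
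Since $\psi^j(1)=1$, one of the elements $\phi_\alpha(c_\alpha)\in\OO_{V,\xi}$ is a unit. This $\phi_\alpha$ is the operator we want.
\end{proof}

\section{Proof}\label{s-proof}

\begin{proof}[Proof of Theorem \ref{t-fpure}]
We may assume that $U$ is affine. Combine Lemma \ref{l-pair} with Theorem \ref{t-point} for (1), and with Theorem \ref{t-finite} for (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
We prove the conclusions for all
\begin{equation}\label{e-bound}
m\ge1880\max\{514,\ 15a+100\}.
\end{equation}
The right hand side is at most $966320\,a$.

The question is local on $U$. After Stein factorization we may assume that $U$ is affine and $\pi$ is a contraction. By Theorem \ref{t-known}(1), $D$ defines a contraction $f:X\to V$ over $U$, and two consecutive multiples of $D$ are pulled back from $V$. Hence $\OO_X(D)=f^*L$ for an ample line bundle $L$ on $V$. If $\dim V\le1$, then our assumptions force $V=U$. Then $V$ is affine and there is nothing to prove.

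Assume $n=\dim V\ge2$. By Theorem \ref{t-known}(5), we may change $\Delta$ so that it is big over $U$ and $K_X+\Delta\sim_\QQ aD$. We are now in the situation of Section \ref{s-mmp}. Put $b=15a+99$. By Theorem \ref{t-operator}, the union of the open sets $V_\phi$, for $\phi$ of weight $b$, contains the generic point of every curve in $V$. So its complement is finite. By Theorem \ref{t-finite}, $L^m$ is globally generated and has no higher cohomology for $m\ge(2n-1)M(n,b)$. We have $N(3,b)=125\max\{514,b+1\}$, and so
$$(2n-1)M(n,b)\le5M(3,b)\le5\cdot376\max\{514,b+1\}.$$
Thus $mD$ is free in the range \eqref{e-bound}.

If $D$ is big over $U$, then $f$ is birational and $(V,f_*\Delta)$ is klt. By Theorem \ref{t-known}(2), both $X$ and $V$ have rational singularities, so $Rf_*\OO_X=\OO_V$. Therefore $H^i(X,\OO_X(mD))=H^i(V,L^m)=0$ for $i>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-main}]
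Put $D=r(K_X+\Delta+A)$. Then
$$2D-K_X-\Delta=(2r-1)(K_X+\Delta+A)+A$$
is nef and big over $U$. Apply \eqref{e-bound} with $a=2$.
\end{proof}

\begin{rem}
We have not tried to optimize the constant, but the linear growth in $a$ cannot be improved. Let $x$ be a general point on a smooth projective curve $C$ of genus $g\ge1$. On $X=C\times\mathbb P^2$ take $\OO_X(D)=\OO_C(x)\boxtimes\OO(1)$. Then $(2g-1)D-K_X$ is ample, and $mD$ is not free for $1\le m\le g$.
\end{rem}

\begin{rem}
Theorem \ref{t-main} falls short of the full analogue of \cite{Kol93} in the following respects. It leaves out projective threefolds with $\nu(D)\le1$. For $\nu(D)=1$ the surface in Proposition \ref{p-local} would be of del Pezzo type over a field, and such surfaces need not be $F$-split in any characteristic \cite{CTW18}. The assumption $p>5$ is used in Theorem \ref{t-known} and in Step 3 of Proposition \ref{p-local}. For $p\le5$, and in dimension at least four, we prove only what is contained in Theorem \ref{t-fpure}.
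\end{rem}

\end{document}
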